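\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pv}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\CM}{\mathrm{CM}_n}
\newcommand{\IPR}{\mathrm{IPR}_n}
\newcommand{\e}{\mathrm e}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Anderson model at strong disorder on random graphs with power-law degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when strong disorder localizes a quantum particle on a scale-free random graph. We study the Anderson model on the local limit of the configuration model with degree exponent $\tau>2$, for a class of potentials that contains the uniform, Gaussian and Cauchy laws. When $\tau>5/2$, strong disorder gives pure point spectrum, even though the mean branching number is infinite for $\tau\le3$. When $\tau\le5/2$, the spectrum is purely absolutely continuous for every sufficiently large disorder strength. On the finite graph, the mean inverse participation ratio of the giant component then vanishes, while for $\tau>5/2$ it is close to one if vertices of degree one are present. The behaviour for $\tau\le 5/2$ has no counterpart on graphs of bounded degree, where strong disorder always localizes.
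\end{abstract}

\section{Introduction}

\subsection{The model}
The degrees in many technological, biological and social networks are well described by a power law, often with an exponent between $2$ and $3$ \cite{AB02}. In this range the degrees have infinite variance, and classical transport is very hard to stop. For instance, a giant component survives when each edge is kept with any fixed positive probability \cite{Jan09}. A quantum particle can be stopped in another way, which removes no edges. Anderson \cite{And58} discovered that a strong random potential traps it. We ask whether this still happens on a scale-free network.

Let $D$ be a random variable with values in $\{1,2,\dots\}$ such that, for some $\tau>2$ and all large $k$,
\begin{equation}\label{deg}
ck^{-\tau}\le \Pv(D=k)\le Ck^{-\tau}.
\end{equation}
In the configuration model $\CM$, each of $n$ vertices receives an independent copy of $D$ as its number of half-edges, one half-edge is added if the total is odd, and the half-edges are matched uniformly. Define the forward degree $B$ by
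\[
p_k=\Pv(B=k)=(k+1)\Pv(D=k+1)/\E[D],\qquad k\ge0.
\]
Thus $\E[B]=\infty$ precisely when $\tau\le3$. Seen from a uniform vertex, $\CM$ converges locally to the unimodular Galton--Watson tree $\T$, whose root $o$ has $D$ children and whose other vertices have offspring law $B$ \cite[Chapter 4]{Hof24}.

On either graph, the \emph{Anderson model} with disorder strength $\lambda$ is the operator
\begin{equation}
H=A+\lambda V .
\end{equation}
Here $A$ is the adjacency operator and $V$ is multiplication by i.i.d.\ variables $(V_x)$ with density $\rho$, independent of the graph. We assume that $\rho$ is either uniform on $[-1,1]$ or \emph{smooth}. By smooth we mean that $\rho$ is Lipschitz, that $\{\rho>0\}$ is an interval containing $0$, and that almost everywhere
\begin{equation}\label{smooth}
\rho(x)+(1+|x|)|\rho'(x)|\le C(1+|x|)^{-2}.
\end{equation}
The Gaussian and Cauchy densities are smooth.

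\paragraph{Notation.}
We write $|x|$ for the generation of $x\in\T$, $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$ for the Green function, and $\mu_x$ for the spectral measure of $\delta_x$. Constants $c,C>0$ may change from line to line. They depend on the laws of $D$ and $V$, but not on $\lambda$, $n$ or the energy $E$. Throughout, $\lambda$ is larger than such a constant. We abbreviate ``with probability tending to one as $n\to\infty$'' to w.h.p.

\subsection{Previous results}
For bounded degrees, the fractional moment method gives a complete answer.

\begin{theorem}[Localization for bounded degrees \cite{AM93,AW15}]\label{thm:AM}
On a graph of bounded degree, with $\rho$ bounded and compactly supported, $H$ almost surely has pure point spectrum for all sufficiently large $\lambda$.
\end{theorem}

Tautenhahn \cite{Tau11} extended this to locally finite graphs on which the number of self-avoiding walks does not grow too fast. On a Galton--Watson tree such a path count works when $\E[B]<\infty$. For $\tau<3$ the number of paths grows doubly exponentially, and it gives no information. Sade, Kalisky, Havlin and Berkovits \cite{SKHB05} studied the localization transition on scale-free networks numerically for $\tau=3.5$, $4$ and $5$. They left out $\tau<3$ because of the small diameter of these networks. To our knowledge, it has remained open whether strong disorder localizes for any $\tau\in(2,3)$.

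On the regular tree with branching number $K$, Klein \cite{Kle98} proved that absolutely continuous spectrum exists at weak disorder. For large $K$, Abou-Chacra, Anderson and Thouless \cite{AAT73} predicted a transition where
\begin{equation}\label{bethe}
4\rho(E/\lambda)\,K\log K\approx\lambda .
\end{equation}
This was confirmed by Bapst \cite{Bap14} and by Aggarwal and Lopatto \cite{AL25}, building on the resonant delocalization criterion of Aizenman and Warzel \cite{AW13}. Liu and Lopatto \cite{LL26} transferred the result to random regular graphs. For random trees, absolutely continuous spectrum is studied in \cite{Kel12,ArB23} when the tree is close to a deterministic one, and more recently in \cite{BO26,GW26}. Semilocalization of adjacency eigenvectors of inhomogeneous random graphs is studied in \cite{BK26}.

Substituting $K=\E[B]$ in \eqref{bethe} suggests that localization disappears at $\tau=3$. We show that it disappears at $\tau=5/2$.

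\subsection{Our results}
Our first result shows that Theorem \ref{thm:AM} can fail at every energy.

\begin{theorem}[No localization for $\tau\le5/2$]\label{thm:ac}
Let $\tau\in(2,5/2]$. There is $\lambda_0$ such that for every $\lambda\ge\lambda_0$, almost surely on the event that $\T$ is infinite, the spectrum of $H$ on $\T$ is purely absolutely continuous and equal to $\R$.
\end{theorem}

The second result shows that the bound on $\tau$ is sharp.

\begin{theorem}[Complete localization for $\tau>5/2$]\label{thm:pp}
Let $\tau>5/2$. There are $s\in(0,1)$ and $\lambda_0$ such that for every $\lambda\ge\lambda_0$, the operator $H$ on $\T$ almost surely has pure point spectrum, and
\begin{equation}\label{fm}
\sup_{\Im z>0}\E\sum_{|x|=\ell}|G(o,x;z)|^s\le C\lambda^{-c(\ell-1)},\qquad \ell\ge1.
\end{equation}
\end{theorem}

We next turn to the finite graph. Assume that $\E[B]>1$, which is automatic for $\tau\le3$. Then the largest component $\mathcal C_n$ of $\CM$ has w.h.p.\ at least $cn$ vertices \cite[Chapter 4]{Hof24}.

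\begin{definition}[Mean inverse participation ratio]
Let $(\psi_\alpha)$ be an orthonormal eigenbasis of $H$ restricted to $\mathcal C_n$. We set $\IPR=|\mathcal C_n|^{-1}\sum_\alpha\sum_v|\psi_\alpha(v)|^4$.
\end{definition}

An eigenvector spread evenly over $N$ vertices contributes $1/N$ to this average.

\begin{theorem}[Eigenvectors of the configuration model]\label{thm:finite}
Assume that $\E[B]>1$.
\begin{enumerate}
\item[(a)] If $\tau\le5/2$ and $\lambda\ge\lambda_0$, then $\IPR\to0$ in probability.
\item[(b)] If $\tau>5/2$ and $\Pv(D=1)>0$, then $\lim_{\lambda\to\infty}\liminf_{n\to\infty}\E[\IPR]=1$.
\end{enumerate}
\end{theorem}

\subsection{Overview of the proofs}
We first explain the exponent informally, for $|E|\lesssim\lambda$. Call a vertex resonant if its Green function is of order one. A vertex of small degree is resonant with probability of order $1/\lambda$. The $k$ children of a vertex shift its energy by about $k/\lambda$, so the same holds up to $k\approx\lambda^2$. Larger hubs are shifted out of resonance by their own neighbours. Keeping only the resonant vertices therefore thins the tree to one with mean offspring about $\E[B\wedge\lambda^2]/\lambda$, which is of order $\lambda^{5-2\tau}$ for $\tau<3$. Summing over the strength of the resonance gains a factor $\log\lambda$, and this decides the case $\tau=5/2$.

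\paragraph{Overview of the proof of Theorem \ref{thm:ac}.} There are two steps.
\begin{enumerate}
\item \emph{A real Green function has few resonances.} If the boundary value of the Green function is real, then a resonance count $\mathcal R(E)$ is $O(1/\log\lambda)$. We prove this by testing the linearized recursion of \cite{AAT73} on a finite range of scales. The mechanism is that of \cite{AW13}, and the strategy of assuming a real boundary value also appears in \cite{Bap14,AL25}.
\item \emph{The hubs supply too many.} We show that vertices of degree about $(\lambda+|E|)^2$ force $\mathcal R(E)\ge c/\sqrt{\log\lambda}$.
\end{enumerate}

\paragraph{Overview of the proofs of Theorems \ref{thm:pp} and \ref{thm:finite}.}
We bound fractional moments with a transfer operator, as is done for regular trees in \cite{Bap14,AL25}. Its kernel now has infinite mass. We control it by showing that the energy shift of a hub is spread out. On the finite graph we use the self-avoiding walk expansion instead, and take this spreading from the leaves attached to each hub.

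\subsection{Discussion and related problems}
The exponent $5/2$ is known from a different question: it is where the largest adjacency eigenvalue of a power-law graph stops being governed by the largest degree \cite{CLV03}. That concerns the extreme end of the spectrum, whereas Theorem \ref{thm:finite} concerns almost all eigenvectors.

Several questions remain. We do not know whether Theorem \ref{thm:finite}(b) holds without leaves. Part (a) gives no rate in $n$ and says nothing about eigenvalue statistics. Finally, for $\tau<5/2$ the quantity $\lambda^{5-2\tau}$ increases with $\lambda$. This suggests that for some degree laws, states localize at moderate disorder and delocalize again as the disorder grows.

\section{Preliminaries}
This section collects the spectral tools and proves the estimate on energy shifts that underlies Theorems \ref{thm:ac} and \ref{thm:pp}.

\subsection{Green functions and spectral measures}
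The next lemma is a standard consequence of unimodularity, see \cite{Nel74,Bor17}. We include the argument because $V$ may be unbounded.

\begin{lemma}[Self-adjointness]\label{lem:sa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported functions on $\T$. The same holds after deleting finitely many edges.
\end{lemma}

\begin{proof}
The bounded equivariant operators on the marked tree form a von Neumann algebra with finite trace $\operatorname{tr}P=\E\langle\delta_o,P\delta_o\rangle$ \cite[Section 5]{AL07}. Let $P$ project onto the $\ell^2$ solutions of $Hu=iu$, and let $\Pi_K$ project onto the functions supported on vertices of degree at most $K$. On these vertices $H$ is a bounded symmetric perturbation of a real multiplication operator, so $P\wedge\Pi_K=0$. Hence $\operatorname{tr}P\le1-\operatorname{tr}\Pi_K\to0$, and $P=0$. Since $H$ is real, both deficiency indices vanish. Deleting an edge is a bounded perturbation.
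\end{proof}

For $x\ne o$, let $\Gamma_x(z)$ be the Green function at $x$ of the subtree $\T_x$ formed by $x$ and its descendants. If $o=x_0,\dots,x_\ell=x$ is the path to $x$, then
\begin{equation}\label{rec}
\frac1{\Gamma_x}=\lambda V_x-z-\sum_{y\text{ child of }x}\Gamma_y,\qquad
G(o,x)=(-1)^\ell\, G(o,o)\prod_{i=1}^\ell\Gamma_{x_i}.
\end{equation}
We write $\Gamma(z)$ for a generic copy of $\Gamma_x(z)$, and $\Gamma^{(n)}(z)$ for its analogue on the subtree cut after $n$ generations. By Lemma \ref{lem:sa}, the Green functions of the truncated trees converge to those of the full tree when $\Im z>0$.

We use the following facts. For (F1)--(F3) see \cite{SW86,AW15}, and for (F4) see \cite{Pet95}.
\begin{itemize}
\item[(F1)] A diagonal Green function has a finite nonzero limit at $E+i0$ for almost every $E$. Its imaginary part is $\pi$ times the absolutely continuous density of the spectral measure. The singular part is carried by the energies where no finite limit exists.
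\item[(F2)] \emph{Spectral averaging.} If $F\ge0$ does not depend on $V_x$, then the average of $\int F\,d\mu_x$ over $V_x$ is at most $\|\rho\|_\infty\lambda^{-1}\int F(E)\,dE$.
\item[(F3)] \emph{Simon--Wolff criterion.} If almost surely $\sup_{\eta>0}\|(H-E-i\eta)^{-1}\delta_o\|<\infty$ for almost every $E$, then $\mu_o$ is almost surely pure point.
\item[(F4)] Let $Q(Z;\ell)=\sup_x\Pv(x\le Z\le x+\ell)$. Then $Q(Z;1)\le C\int_0^1|\E\,\e^{itZ}|\,dt$ (Esseen). A sum $S$ of $k$ independent copies of $Z$ satisfies $Q(S;\ell)\le C[k(1-Q(Z;\ell))]^{-1/2}$ (Kolmogorov--Rogozin).
\end{itemize}

\subsection{Scales and the bare potential}
Put $a=\min\{\tau-2,3/4\}$, so that $p_k\le Ck^{-1-a}$ for $k\ge1$. Fix $\delta\in(0,1/10)$ small and $M\ge2$ large, such that
\begin{equation}\label{par1}
(2-3\delta)a\ge5\delta,\qquad aM\ge2.
\end{equation}
When $\tau>5/2$, so that $a>1/2$, we also require
\begin{equation}\label{par2}
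(2-3\delta)a\ge1+2\delta,\qquad M(a-\tfrac12)\ge8 .
\end{equation}
For $E\in\R$ define
\[
\Lambda=\lambda+|E|,\qquad k_*=\Lambda^{2-3\delta},\qquad u_*=\Lambda^{1-\delta},\qquad \mathcal I=(\Lambda^{-M},\Lambda^{1/2}).
\]
Let $X=\lambda V_o-E$. Its density $g$ satisfies $g(y)\le C\lambda(\lambda+|y+E|)^{-2}$. Hence there is $C_1\ge2$ with
\begin{equation}\label{gb}
g\le C/\lambda\ \text{ on }\R,\qquad g(y)\le (C_1-1)/\Lambda\ \text{ for }|y|\le3\Lambda/4 .
\end{equation}
The same bound gives, for every measure $\sigma$ on $\R$,
\begin{equation}\label{smo}
\sup_y\int g(y+u)\,\sigma(du)\le C\sup_x\sigma([x,x+1]).
\end{equation}
We also use, for $0<s<1$ and $f\ge0$, the elementary inequality
\begin{equation}\label{interp}
\int|y|^{-s}f(y)\,dy\le C_s\|f\|_\infty^s\|f\|_1^{1-s}.
\end{equation}

The uniform density has jumps, which need separate treatment. Set $\varepsilon=\frac12\e^{-400}$. For uniform $\rho$, we call $E$ an \emph{edge energy} if $\big||E|-\lambda\big|\le\varepsilon\lambda$. All other energies, and all energies for smooth $\rho$, are \emph{regular}. For regular $E$ let
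\[
\gamma=\frac{m(E/\lambda)}{\lambda},\qquad\text{where}\qquad m(x)=\lim_{\eta\downarrow0}\int\frac{\rho(w)\,dw}{w-x-i\eta}.
\]

\begin{lemma}[The bare potential]\label{lem:bare}
There is $c_1>0$ such that the following holds for $|u|\le u_*$ and $t\in\mathcal I$. If $E$ is regular, then $2c_1/\Lambda\le|\gamma|\le C/\Lambda$ and
\begin{equation}\label{bare1}
\E\,\e^{it/(X-u)}=1+it\gamma+O(t\Lambda^{-1-\delta}\log\Lambda).
\end{equation}
If $E$ is an edge energy, then $-\operatorname{sgn}(E)\Im\E\,\e^{it/(X-u)}\ge2c_1t/\Lambda$.
\end{lemma}

\begin{proof}
Away from the jumps of $\rho$, the function $m$ is continuous and $\Im m=\pi\rho$. Where $\rho(x)=0$, the number $m(x)$ is real and has the sign of $-x$. Moreover
\begin{equation}\label{minf}
1+xm(x)=\int\frac{w\rho(w)\,dw}{w-x-i0}\longrightarrow0\qquad(|x|\to\infty).
\end{equation}
Indeed, the region $|w-x|\le|x|/2$ contributes $O(1/|x|)$ by \eqref{smooth}, and dominated convergence handles the rest. The bounds on $|\gamma|$ follow.

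Let $E$ be regular. With $\theta=\varepsilon/4$, the function $g$ is $C\Lambda^{-2}$-Lipschitz on $[-\theta\Lambda,\theta\Lambda]$. Put $h(y)=\e^{it/y}-1$. Since $\int(\cos(t/y)-1)\,dy=-\pi t$ and $\gamma=\mathrm{p.v.}\!\int g(y)y^{-1}dy+i\pi g(0)$,
\[
\E\,h(X)-it\gamma=\int\big(h(y)-it/y\big)\big(g(y)-g(0)\big)\,dy .
\]
The first factor is at most $\min\{2t/|y|,t^2/y^2\}$ in modulus. Splitting at $|y|=\theta\Lambda$ bounds the integral by $Ct^2\Lambda^{-2}\log\Lambda\le Ct\Lambda^{-3/2}\log\Lambda$.

To include the shift $u$, take a $C/\Lambda$-Lipschitz cutoff $\chi$ that equals $1$ on $|y|\le\theta\Lambda/4$ and $0$ on $|y|\ge\theta\Lambda/2$. We have
\begin{equation}\label{hint}
\int_{|y|\le\Lambda}|h(y)|\,dy\le Ct\log\Lambda .
\end{equation}
So replacing $X$ by $X-u$ changes $\E(\chi h)(X)$ by at most $C|u|\Lambda^{-2}t\log\Lambda$. The function $(1-\chi)h$ is $Ct\Lambda^{-2}$-Lipschitz, so its expectation changes by at most $C|u|t\Lambda^{-2}$. This proves \eqref{bare1}.

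Finally let $E>0$ be an edge energy, the case $E<0$ being its mirror image. Then $X-u$ is uniform on an interval $[-\alpha,\beta]$ with $\alpha\ge\lambda$ and $|\beta|\le2\varepsilon\lambda$. Using $\sin(t/y)\ge t/(2y)$ for $y\ge t$,
\[
-\Im\E\,\e^{it/(X-u)}=\frac1{2\lambda}\int_{|\beta|}^\alpha\sin(t/y)\,dy\ge\frac t{2\lambda}\Big(\frac12\log\frac1{2\varepsilon}-1\Big)\ge\frac t{2\Lambda}.\qedhere
\]
\end{proof}

\subsection{The energy shift of a vertex}
For a real random variable $Z$, let $\phi$ be its characteristic function and $S_k$ the sum of $k$ independent copies. We consider two conditions:
\begin{align}
&1/Z\text{ has a density that is at most }C_1/\Lambda\text{ on }[-\Lambda/2,\Lambda/2],\tag{A1}\\
&|1-\phi(t)|\ge c_1t/\Lambda\quad\text{for }t\in\mathcal I.\tag{A2}
\end{align}
If $N$ is an independent geometric variable on $\{0,1,\dots\}$ with mean $K$, then
\begin{equation}\label{geo}
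\E\,\e^{itS_N}=\frac1{1+K(1-\phi(t))},\qquad |1+K(1-\phi(t))|\ge\max\{1,K|1-\phi(t)|\}.
\end{equation}

\begin{lemma}[Spreading of sums]\label{lem:sums}
Let $I$ be an interval of length one. Under {\rm(A1)}, for $k\le k_*$,
\begin{equation}\label{sum1}
\Pv(|S_k|>u_*)\le\Lambda^{-\delta},\qquad \Pv(S_k\in I,\,|S_k|>u_*)\le C\Lambda^{-1-\delta}.
\end{equation}
Under {\rm(A2)},
\begin{equation}\label{sum2}
\sum_{0\le k\le\Lambda^M}\Pv(S_k\in I)\le C\Lambda\log\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
By (A1), $Z$ has density at most $C_1/(\Lambda w^2)$ at $|w|\ge2/\Lambda$. Hence $b:=k\E[|Z|\wedge\Lambda]$ satisfies $b/u_*\le C\Lambda^{-2\delta}\log\Lambda$, and Markov's inequality gives the first bound.

Let $w_0=\delta u_*/2$. Conditioning on the other summands shows that $S_k\in I$ with some summand of modulus above $w_0$ has probability at most $kC_1/(\Lambda w_0^2)\le C\Lambda^{-1-\delta}$. By the Chernoff bound, $|S_k|>u_*$ with no such summand has probability at most $(\e b/u_*)^{u_*/w_0}\le\Lambda^{-2}$. This gives the second bound.

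For \eqref{sum2}, take $K=\Lambda^M$, so that $\Pv(N=k)\ge c/K$ for $k\le K$. By (F4) and \eqref{geo}, the sum is at most
\[
CK\,\Pv(S_N\in I)\le CK\Lambda^{-M}+C\int_{\Lambda^{-M}}^1\frac{\Lambda}{c_1t}\,dt.\qedhere
\]
\end{proof}

At a real energy $E$, the variables $\Gamma^{(n)}(E)$ are almost surely finite and real. They inherit the properties of the bare potential, uniformly in $n$.

\begin{proposition}[Uniform control on finite trees]\label{prop:ind}
For all $E\in\R$ and $n\ge0$, the variable $Z=\Gamma^{(n)}(E)$ satisfies {\rm(A1)}, {\rm(A2)} and $\Pv(|1/Z|>C\Lambda)\le1/4$. If $E$ is regular, then also
\begin{equation}\label{phi}
|\phi(t)-1-it\gamma|\le t\Lambda^{-1-\delta/2}\qquad\text{for }t\in\mathcal I.
\end{equation}
\end{proposition}

\begin{proof}
For $n=0$ we have $1/Z=X$, and we apply \eqref{gb} and Lemma \ref{lem:bare}. Assume the claim for $n$, and form $S_k$ from copies of $\Gamma^{(n)}(E)$. By \eqref{rec}, $1/\Gamma^{(n+1)}(E)$ has the law of $Y=X-S_B$, with $X$ independent of $S_B$.

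Let $\mathcal E=\{|S_B|>u_*\}$. By \eqref{sum1} and \eqref{par1},
\begin{equation}\label{exc}
\Pv(\mathcal E)\le\Lambda^{-\delta}+Ck_*^{-a}\le C\Lambda^{-\delta}.
\end{equation}
This gives the bound on $\Pv(|Y|>C\Lambda)$. For a unit interval $I$, we split according to $B\le k_*$, $k_*<B\le\Lambda^M$ and $B>\Lambda^M$. Lemma \ref{lem:sums} and \eqref{par1} give
\[
\Pv(S_B\in I,\mathcal E)\le C\Lambda^{-1-\delta}+Ck_*^{-1-a}\Lambda\log\Lambda+C\Lambda^{-aM}\le C\Lambda^{-1-\delta}.
\]
By \eqref{smo}, the event $\mathcal E$ therefore contributes at most $C\Lambda^{-1-\delta}\le1/\Lambda$ to the density of $Y$. On $\mathcal E^c$, the law of $Y$ is a mixture of the laws of $X-u$ with $|u|\le u_*$. Now (A1) follows from \eqref{gb}.

By \eqref{hint} and \eqref{exc},
\[
\E\big[|\e^{it/Y}-1|;\mathcal E\big]\le C\Lambda^{-1-\delta}t\log\Lambda+\Pv(\mathcal E)\,t/\Lambda\le Ct\Lambda^{-1-\delta}\log\Lambda .
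\]
Applying Lemma \ref{lem:bare} on $\mathcal E^c$ yields \eqref{phi}, and hence (A2), for regular $E$. For edge energies it yields $|\Im\phi(t)|\ge c_1t/\Lambda$, which implies (A2). No constant depends on $n$, so the induction closes for large $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:ac}}
Fix $r_0\in(0,1/2]$ such that $\rho\ge r_0$ on $[-2r_0,2r_0]$, with $r_0=1/2$ in the uniform case. Call $E$ \emph{stable} if $\Gamma(E+i\eta)$ converges almost surely, as $\eta\downarrow0$, to a finite real limit $\Gamma$. For stable $E$, let $S_k$ be the sum of $k$ independent copies of this limit, and define
\[
\mathcal R(E)=\frac1\lambda\sum_{k\ge1}kp_k\,\Pv\big(|E+S_{k-1}|<r_0\lambda\big).
\]
The next two propositions together show that no energy is stable.

\begin{proposition}[Upper bound on the resonance count]\label{prop:up}
If $E$ is stable, then $\mathcal R(E)\le C/\log\lambda$.
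\end{proposition}

\begin{proof}
Put $L=r_0\lambda/2$, $v_+=1/(4L)$ and $v_-=2v_+/L^2$. For $z=E+i\eta$ define
\[
F(v)=\Pv\big(\Im\Gamma(z)\ge v,\ |\Gamma(z)|\le L\big).
\]
Suppose the root has $k$ children, with Green functions $\Gamma_1,\dots,\Gamma_k$ at $z$. Consider the event
\[
O_j=\Big\{\Big|E+\Re\sum_{i\ne j}\Gamma_i\Big|<r_0\lambda,\quad \eta+\Im\sum_{i\ne j}\Gamma_i<v_-\Big\},
\]
which is independent of $\Gamma_j$. Let $\mathcal R_\eta=\lambda^{-1}\sum_kkp_k\Pv(O_1\mid B=k)$. By stability and Fatou's lemma, $\liminf_{\eta\downarrow0}\mathcal R_\eta\ge\mathcal R(E)$. It suffices to bound $\mathcal R_\eta$ when it is positive.

Write $1/\Gamma(z)=R-iJ$, and work on $O_j\cap\{|\Gamma_j|\le L\}$. There $\Im\Gamma_j\le J\le2L$. Given the subtrees of the children, $R$ has density at least $r_0/\lambda$ on $[-L,L]$. If $R\in[1/L,L]$, then
\begin{equation}\label{amp}
|\Gamma(z)|\le L,\qquad \Im\Gamma(z)=\frac J{R^2+J^2}\ge\min\Big\{\frac{\Im\Gamma_j}{2R^2},\,v_+\Big\}.
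\end{equation}

We first show that $F(v_+)>0$. We have $\Im\Gamma(z)>0$ and $\Pv(|\Gamma(z)|>L)\le C/(\lambda L)<1$, so $F(v)>0$ for some $v>0$. Taking $R\in[1/L,1/2]$ in \eqref{amp} shows that $F(v)>0$ implies $F(\min\{2v,v_+\})>0$. Iterating gives the claim.

The events $O_j\cap\{\Im\Gamma_j\ge v_-\}$ are disjoint for different $j$. Summing over $j$ and $k$ and using \eqref{amp}, we obtain for $v\in[v_-,v_+]$ that
\[
F(v)\ge r_0\mathcal R_\eta\int_{1/L}^LF\big(\max\{2vr^2,v_-\}\big)\,dr\ge\frac{r_0\mathcal R_\eta}{2\sqrt{2v}}\int_{v_-}^{v_+}\frac{F(w)}{\sqrt w}\,dw .
\]
In the last step we substituted $w=2vr^2$, noting that $w\in[v_-,v_+]$ forces $r\in[1/L,L]$. Multiply by $v^{-1/2}$ and integrate over $[v_-,v_+]$. The same positive finite integral appears on both sides. Cancelling it gives $r_0\mathcal R_\eta\log(L^2/2)\le2\sqrt2$.
\end{proof}

\begin{proposition}[Lower bound on the resonance count]\label{prop:low}
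If $\tau\le5/2$ and $E$ is stable, then $\mathcal R(E)\ge c/\sqrt{\log\lambda}$.
\end{proposition}

\begin{proof}
By \eqref{deg}, there is $k_1$ such that $kp_k\ge ck^{-1/2}$ for $k\ge k_1$.

\emph{Regular energies.} We first transfer \eqref{phi} to the limit $\Gamma$. For $t>0$, the function $z\mapsto\exp(it\Gamma^{(n)}(z))$ is analytic and bounded by one in the upper half-plane. Therefore
\[
\E\,\e^{it\Gamma^{(n)}(E+i\eta)}=\int\E\,\e^{it\Gamma^{(n)}(E')}\,\frac{\eta\,dE'}{\pi((E'-E)^2+\eta^2)} .
\]
For $t\in\mathcal I$, the bound \eqref{phi} holds at all $E'$ near $E$, and $\gamma$ and $\Lambda$ are continuous there. Letting $n\to\infty$ and then $\eta\downarrow0$ proves \eqref{phi} for $\Gamma$, and hence also (A2).

Let $N$ be geometric with mean $K=\Lambda^2$, and put $x=E/\lambda$. We compare $S_N$ with
\[
U=K\xi W/\lambda,\qquad W=\Re m(x)+\zeta\,\Im m(x),
\]
where $\xi$ is standard exponential and $\zeta$ is an independent standard Cauchy variable. For $t>0$ we have $\E\,\e^{itU}=(1-iKt\gamma)^{-1}$. By \eqref{geo}, \eqref{phi} and $\Im\gamma\ge0$,
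\[
\big|\E\,\e^{itS_N}-\E\,\e^{itU}\big|\le\frac{CKt\Lambda^{-1-\delta/2}}{(Kt/\Lambda)^2}=\frac{C\Lambda^{-1-\delta/2}}t,\qquad t\in\mathcal I.
\]
Fix $f\in C^\infty$ supported in $(-r_0,r_0)$, with $0\le f\le1$ and $f(0)=1$. We use Fourier inversion, together with the rapid decay of $\hat f$ for $t\ge\Lambda^{1/2}$. This gives
\begin{equation}\label{cmp}
\Big|\E f\Big(\frac{E+S_N}\lambda\Big)-\E f\Big(\frac{E+U}\lambda\Big)\Big|\le C\lambda\big(\Lambda^{-M}+\Lambda^{-1-\delta/2}\log\Lambda+\Lambda^{-2}\big).
\end{equation}

The second expectation equals $\Psi(x)=\E f\big(x+(1+|x|)^2\xi W\big)$. We claim that
\[
\Psi(x)\ge c/(1+|x|)=c\lambda/\Lambda .
\]
The function $\Psi$ is continuous away from the jumps of $\rho$. It is also positive there, since $W$ has full support if $\rho(x)>0$, and has the sign of $-x$ if $\rho(x)=0$. This proves the claim for bounded $x$. For large $|x|$, \eqref{minf} shows that $\omega=-(1+|x|)^2W/x$ lies in $[1/2,2]$ with probability at least $1/2$. Given such an $\omega$, the variable $x-x\omega\xi$ has density at least $c/|x|$ on $[-r_0,r_0]$. The claim follows.

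The right side of \eqref{cmp} is $o(\lambda/\Lambda)$ as $\lambda\to\infty$, uniformly in $E$. Hence $\Pv(|E+S_N|<r_0\lambda)\ge c\lambda/\Lambda$. Since $\Pv(N=k-1)\le C(Kk)^{-1/2}$, we have $kp_k\ge c\Lambda\,\Pv(N=k-1)$ for $k\ge k_1$. Therefore
\[
\mathcal R(E)\ge\frac{c\Lambda}\lambda\Big(\frac{c\lambda}\Lambda-\frac{k_1}K\Big)\ge c .
\]

\emph{Edge energies.} Here $\rho$ is uniform, and we may take $E>0$. Passing to the limit in \eqref{rec}, $1/\Gamma$ has the law of $X-S_B$. Its density is at most $1/(2\lambda)$, so (A1) holds, and so does \eqref{exc}. Moreover,
\[
\Pv(|\Gamma|>\lambda)\le\lambda^{-2},\qquad \E[\Gamma^2;|\Gamma|\le\lambda]\le1 .
\]
Let $b=-\lambda\E[\Gamma;|\Gamma|\le\lambda]$. Conditionally on $S_B=u$, this quantity is at most $C\log\lambda$ in modulus. If $|u|\le u_*$, then with $\alpha,\beta$ as in the proof of Lemma \ref{lem:bare} it equals
\[
\tfrac12\log\big(\alpha/\max\{|\beta|,1/\lambda\}\big)\ge200 .
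\]
By \eqref{exc} we get $100\le b\le C\log\lambda$.

Now take $k$ with $|kb/\lambda^2-1|\le1/8$. Truncation and Chebyshev's inequality give
\[
\Pv\big(|S_k+kb/\lambda|>\lambda/4\big)\le17k/\lambda^2\le1/2 .
\]
So $|E+S_k|<\lambda/2$ with probability at least $1/2$. Summing over these $k$ yields $\mathcal R(E)\ge c\lambda^{-1}(\lambda^2/b)^{1/2}=c/\sqrt b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
For large $\lambda$, Propositions \ref{prop:up} and \ref{prop:low} show that no energy is stable. By (F1) and Fubini's theorem, for almost every $E$ all the limits $\Gamma_x(E+i0)$ are almost surely finite and nonzero. For such $E$ we have $q:=\Pv(\Gamma(E+i0)\in\R)<1$.

We use the zero--one argument of \cite{ASW06,AW13}. By \eqref{rec},
\begin{equation}\label{imrec}
\Im\Gamma_x=|\Gamma_x|^2\sum_{y\text{ child of }x}\Im\Gamma_y\qquad\text{at }E+i0 .
\end{equation}
Thus $q=\sum_kp_kq^k$, so $q$ is the extinction probability. Finite trees have real boundary values. Hence $\Im\Gamma_y(E+i0)>0$ almost surely whenever $\T_y$ is infinite.

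Suppose that $\T$ is infinite, and fix a vertex $x$. Write $G(x,x;z)=(\lambda V_x-z-\Sigma_x(z))^{-1}$, where $\Sigma_x$ does not depend on $V_x$. Choose $y$ with $|y|>|x|$ and $\T_y$ infinite. Rerooting the tree at $x$ does not change $\T_y$. Applying \eqref{imrec} in the rerooted tree along the path from $y$ to $x$, we see that $\Sigma_x(E+i0)$ is finite with positive imaginary part outside a Lebesgue null set $N_x$.

Outside $N_x$, the limit $G(x,x;E+i0)$ is finite with positive imaginary part. By (F1), the absolutely continuous density of $\mu_x$ is positive almost everywhere, and the singular part is carried by $N_x$. The set $N_x$ is determined by $\Sigma_x$, so (F2) gives $\mu_x(N_x)=0$ almost surely. This holds for every $x$.
\end{proof}

\section{Proof of Theorem \ref{thm:pp}}
Let $\tau>5/2$, and fix $s<1$ with $s\ge3/2-a$ and $M(1-s)\le\delta/4$. In particular, $s\ge3/4$. We work at a real energy $E$ on finite trees.

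\subsection{The transfer operator}
Fix $n$, form $S_k$ from copies of $\Gamma^{(n)}(E)$, and let $g_k$ be the density of $X-S_k$. Put $\kappa=\sum_{k\ge1}kp_k\,g_{k-1}$. For a measure $\nu$ on $\R$, define $\mathsf T_n\nu$ by
\[
\int f\,d(\mathsf T_n\nu)=\iint f(1/y)\,|y|^{-s}\kappa(y+w)\,dy\,\nu(dw).
\]
Its density at $v$ is $|v|^{s-2}\int\kappa(1/v+w)\,\nu(dw)$. Let $\|\nu\|$ be the least number $b$ such that
\[
\nu(\R)\le b\qquad\text{and}\qquad\nu(dw)\le b\,|w|^{s-2}dw\ \text{ on }\{|w|>\Lambda/8\}.
\]

\begin{lemma}[Contraction]\label{lem:con}
For all $E$, $n$ and $\nu$, we have $\|\mathsf T_n\nu\|\le\lambda^{-\delta/3}\|\nu\|$.
\end{lemma}

\begin{proof}
Let $\|\nu\|\le1$. It suffices to bound by $C\Lambda^{-\delta/2}$ the two quantities
\[
\mathsf A=\iint|y|^{-s}\kappa(y+w)\,dy\,\nu(dw),\qquad
\mathsf B=\sup_{|y|\le8/\Lambda}\int\kappa(y+w)\,\nu(dw).
\]
Split $\kappa=\kappa_1+\kappa_2+\kappa_3$. Here $\kappa_1$ collects the contribution of $\{k\le k_*,|S_{k-1}|\le u_*\}$, $\kappa_3$ that of $k>\Lambda^M$, and $\kappa_2$ the rest. By \eqref{par2},
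\begin{equation}\label{mass}
k_*^{-a}\le\Lambda^{-1-2\delta},\qquad\sum_{k\le k_*}kp_k\le Ck_*^{1-a}\le C\Lambda^{1-5\delta}.
\end{equation}

\emph{The part $\kappa_1$.} This is a mixture of the functions $g(\cdot+u)$ with $|u|\le u_*$, of total mass at most $C\Lambda^{1-5\delta}$. If $|w|\le\Lambda/8$, then \eqref{gb} gives $g(y+w+u)\le C/\Lambda$ for $|y|\le\Lambda/2$. These $w$ contribute at most $C\Lambda^{1-5\delta-s}$ to $\mathsf A$ and $C\Lambda^{-5\delta}$ to $\mathsf B$.

For $|w|>\Lambda/8$ we use the density bound on $\nu$. The contribution to $\mathsf B$ is at most $C\Lambda^{s-2}\|\kappa_1\|_1$. By scaling,
\[
\sup_x\int_{|w|>\Lambda/8}|x-w|^{-s}|w|^{s-2}\,dw\le C/\Lambda,
\]
so the contribution to $\mathsf A$ is at most $C\|\kappa_1\|_1/\Lambda$. All four terms are $O(\Lambda^{-4\delta})$.

\emph{The part $\kappa_2$.} Proposition \ref{prop:ind} allows us to apply Lemma \ref{lem:sums}. With \eqref{smo} and \eqref{mass} it gives
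\[
\|\kappa_2\|_\infty\le C\Lambda^{1-5\delta}\Lambda^{-1-\delta}+Ck_*^{-a}\Lambda\log\Lambda\le C\Lambda^{-\delta}.
\]
This bounds the contribution to $\mathsf B$. Since $\|\kappa_2\|_1\le\Lambda^M$, \eqref{interp} bounds the contribution to $\mathsf A$ by $C\Lambda^{-\delta s+M(1-s)}\le C\Lambda^{-\delta/2}$.

\emph{The part $\kappa_3$.} The variable $Y=1/\Gamma^{(n)}(E)$ has density at most $C/\lambda$, and $\Pv(|Y|>C\Lambda)\le1/4$. For an interval $I$ of length $\Lambda^{-3}$, the set $\{|y|\le C\Lambda:1/y\in I\}$ has measure at most $C/\Lambda$. Hence $Q(\Gamma^{(n)}(E);\Lambda^{-3})\le1/2$. By (F4) and \eqref{smo}, $\|g_k\|_\infty\le C\Lambda^3k^{-1/2}$. By \eqref{interp}, the contributions to both $\mathsf A$ and $\mathsf B$ are at most
\[
C\Lambda^3\sum_{k>\Lambda^M}k^{-a-s/2}\le C\Lambda^{3-M(a-1/2)/2}\le C\Lambda^{-1}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof}
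Consider a Galton--Watson tree with offspring law $B$ and root $x_0$, cut after $n$ generations. For $\ell\le n$ define
\[
\nu_{n,\ell}(\cdot)=\E\Big[\sum_{x_0,\dots,x_\ell}\prod_{i=0}^\ell|\Gamma_{x_i}|^s;\ \Gamma_{x_0}\in\cdot\,\Big],
\]
where the sum is over descending paths. If $x_0$ has $k$ children, there are $k$ choices of $x_1$, and the other $k-1$ subtrees are independent of that of $x_1$. So \eqref{rec} gives $\nu_{n+1,\ell+1}=\mathsf T_n\nu_{n,\ell}$. Since $1/\Gamma^{(n)}(E)$ has bounded density, $\|\nu_{n,0}\|\le C$. Lemma \ref{lem:con} now gives $\nu_{n,\ell}(\R)\le C\lambda^{-\delta\ell/3}$.

Let $G_n$ be the Green function of $\T$ cut after $n\ge\ell$ generations. In \eqref{rec}, only the factor $G_n(o,o)$ depends on $V_o$, and the $V_o$-average of $|G_n(o,o)|^s$ is at most $C$. Thus, for every real $E$,
\begin{equation}\label{fmreal}
\E\sum_{|x|=\ell}|G_n(o,x;E)|^s\le C\,\E[D]\,\nu_{n-1,\ell-1}(\R)\le C\lambda^{-\delta(\ell-1)/3}.
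\end{equation}

The function $G_n(o,x;\cdot)$ is rational, with simple real poles, and vanishes at infinity. As $s<1$, the subharmonic function $|G_n(o,x;\cdot)|^s$ is at most the Poisson integral of its boundary values. So \eqref{fmreal} extends to $\Im z>0$, and Fatou's lemma as $n\to\infty$ gives \eqref{fm}.

Finally, $\|(H-z)^{-1}\delta_o\|^s\le\sum_x|G(o,x;z)|^s$. The left side increases as $\Im z$ decreases, and the right side has bounded expectation. Hence (F3) applies, and $\mu_o$ is almost surely pure point. By unimodularity, the same holds for every $\mu_x$. \qed

\section{Proof of Theorem \ref{thm:finite}}
In this section $H$ acts on $\CM$, $o$ is a uniform vertex, and $(\psi_\alpha)$ are the real normalized eigenvectors of $H$ on the whole graph. The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in $(V_x)$. With $\iota(v)=\sum_\alpha\psi_\alpha(v)^4\le1$, the quantity $\IPR$ is the average of $\iota$ over $\mathcal C_n$. Since $|\mathcal C_n|\ge cn$ w.h.p., it suffices to prove
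\begin{equation}\label{goal}
\text{(a)}\ \ \lim_{n\to\infty}\E[\iota(o);o\in\mathcal C_n]=0,\qquad
\text{(b)}\ \ \lim_{\lambda\to\infty}\limsup_{n\to\infty}\E[1-\iota(o)]=0 .
\end{equation}

\subsection{Proof of part (a)}
The triangular kernel has a nonnegative Fourier transform. So for every $t_0>0$,
\[
\iota(o)\le\frac1{t_0}\int_{-t_0}^{t_0}\Big(1-\frac{|t|}{t_0}\Big)|\hat\mu_o(t)|^2\,dt .
\]
Couple $\CM$ with $\T$ so that their marked neighbourhoods of any fixed radius eventually agree. By Lemma \ref{lem:sa}, $\mu_o$ converges weakly to its counterpart on $\T$, so the right side converges as well. As $t_0\to\infty$, its limit tends to the sum of the squared atoms of the spectral measure on $\T$. By Theorem \ref{thm:ac}, this sum is zero when $\T$ is infinite.

For fixed $R$, the event $\{o\in\mathcal C_n\}$ is w.h.p.\ contained in the local event that the component of $o$ has at least $R$ vertices. Letting $n\to\infty$ and then $t_0,R\to\infty$ proves \eqref{goal}(a). \qed

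\subsection{Proof of part (b)}
Fix $s\in(2(1-a),1)$ and a compact interval $J$ in the interior of $\{\rho>0\}$. Constants may now depend on $J$. Write $G^U$ for the Green function with the vertex set $U$ removed, and put
\[
\varphi_E(x)=\sum_{y\ne o}A_{oy}G^{\{o\}}(y,x;E),\qquad F(E)=\min\Big\{1,\sum_{x\ne o}|\varphi_E(x)|^s\Big\}.
\]
We set $F=1$ at the finitely many energies where $G^{\{o\}}$ is undefined.

\begin{lemma}[Path sum]\label{lem:path}
We have $\limsup_{n\to\infty}\sup_{E\in\lambda J}\E F(E)\le C\lambda^{2(1-a)-s}$.
\end{lemma}

\begin{proof}
Iterating the resolvent identity gives the self-avoiding walk expansion \cite{AW15}
\[
\varphi_E(x)=\sum_{o=x_0,\dots,x_\ell=x}(-1)^{\ell-1}\prod_{i=1}^\ell G^{\{x_0,\dots,x_{i-1}\}}(x_i,x_i;E),
\]
where parallel edges give distinct walks. Fix a walk, and let $L_i$ be the number of leaves attached to $x_i$ that are not on it. The $i$th factor has the form $(X-\sum_{j\le L_i}1/X_j-w)^{-1}$. Here $X$ and the $X_j$ are the values of $\lambda V-E$ at $x_i$ and at these leaves. Neither $w$ nor any later factor depends on them.

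For $E\in\lambda J$ we have $g\ge c/\lambda$ on $[-1,1]$. With $X'$ an independent copy of $X$, for $0<t\le1$,
\[
1-|\E\,\e^{it/X}|^2=\E\big[1-\cos(t/X-t/X')\big]\ge c\,\Pv(t/2\le|X|\le t)\,\Pv(|X'|\ge2)\ge ct/\lambda .
\]
By (F4), \eqref{gb} and \eqref{smo}, the denominator of the $i$th factor has density at most $C\min\{1/\lambda,\lambda/L_i\}$. Put $\omega(k)=\min\{1/\lambda,\lambda/k\}^s$. Integrating the factors in the order $i=1,\dots,\ell$ and using \eqref{interp}, the $s$th moment of the product is at most $\prod_iC\omega(L_i)$.

We now average over the matching, given the degrees $(D_v)$ and $o$. Let $\mathcal L_n$ be the number of half-edges. For some $\beta>0$, there are w.h.p.\ at least $\beta\mathcal L_n+2$ leaves, and we assume this. Any $\ell$ prescribed disjoint pairs of half-edges are matched with probability
\[
\prod_{i=0}^{\ell-1}(\mathcal L_n-2i-1)^{-1}\le(2\e/\mathcal L_n)^\ell .
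\]
Condition on the edges of the walk, and take $h$ of the remaining half-edges at its vertices. Pairing them one at a time shows that none is matched to a leaf with probability at most $(1-\beta)^{h/2}$.

Call $i$ \emph{poor} if $L_i\le\beta'D_{x_i}$, where $\beta'>0$ is small. Take a union bound over which half-edges are matched to leaves. For every set $\mathcal S$ of indices, this gives
\[
\Pv(\text{all }i\in\mathcal S\text{ are poor})\le\prod_{i\in\mathcal S}(1-\beta)^{((1-\beta')D_{x_i}-2)/2}\sum_{j\le\beta'D_{x_i}}\binom{D_{x_i}}{j}\le\prod_{i\in\mathcal S}C\e^{-cD_{x_i}} .
\]
We have $\omega(L_i)\le C\omega(D_{x_i})+\lambda^{-s}\mathbf 1\{i\text{ poor}\}$ and $\lambda^{-s}\e^{-ck}\le C\omega(k)$. Expanding the product, we obtain $\E\prod_i\omega(L_i)\le\prod_iC\omega(D_{x_i})$.

There are at most $D_o\prod_{i\ge1}D_{x_i}^2$ choices of half-edges along given vertices. Hence
\[
\E\big[F(E)\mid(D_v),o\big]\le D_o\sum_{\ell\ge1}\Big(\frac C{\mathcal L_n}\sum_vD_v^2\,\omega(D_v)\Big)^\ell .
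\]
By the law of large numbers, the expression in brackets converges in probability to
\[
C\,\E[D^2\omega(D)]/\E[D]\le C\sum_{k\ge1}k^{-a}\omega(k)\le C\lambda^{2(1-a)-s},
\]
which is less than $1/2$ for large $\lambda$. The average of $D_o$ is $\mathcal L_n/n$, which converges to $\E[D]$. Since $F\le1$, the lemma follows.
\end{proof}

Let $\psi$ be a normalized eigenvector whose eigenvalue $E$ is not a pole of $G^{\{o\}}$. Then $\psi(x)=-\psi(o)\varphi_E(x)$ for $x\ne o$, so
\[
1-\psi(o)^2\le\min\{1,\|\varphi_E\|_2^2\}\le F(E).
\]
The inequality $1-\psi(o)^2\le F(E)$ is trivial at the poles. Therefore
\[
1-\iota(o)=\sum_\alpha\psi_\alpha(o)^2\big(1-\psi_\alpha(o)^2\big)\le\mu_o(\R\setminus\lambda J)+\int_{\lambda J}F\,d\mu_o .
\]
The function $F$ does not depend on $V_o$. By (F2) and Lemma \ref{lem:path}, the expectation of the last term vanishes as $n\to\infty$ and then $\lambda\to\infty$.

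For the first term, $\int(E-\lambda V_o)^2\,\mu_o(dE)=\|A\delta_o\|^2\le D_o^2$, and $D_o$ is tight. In the same limit, $\E\mu_o(\R\setminus\lambda J)$ is therefore at most $\Pv(V_o\notin J)$. This probability can be made arbitrarily small by enlarging $J$, which proves \eqref{goal}(b). \qed

\end{document}
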